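\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\nn}{\mathbf{n}}

\title{Uniqueness Theorems without Rod Structure\\ for Five-Dimensional Vacuum Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every regular, non-extremal, stationary and asymptotically flat vacuum black hole in five dimensions, with two rotational Killing vector fields and a connected horizon, is a Myers-Perry black hole or a Pomeransky-Sen'kov black ring. Nothing is assumed about the horizon topology or the rod structure. In particular, this class contains no black lenses and no black holes with exterior bubbles. For disconnected horizons we show that the rod structure and the local charges, which the known uniqueness theorems require, can be replaced by the number of horizons and finitely many coefficients measured at infinity. Both results follow from an indefinite inner product, built from the metric on the axis, which has exactly one negative direction for each horizon.
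\end{abstract}

\tableofcontents

\section{Introduction and Summary}

Five-dimensional vacuum gravity has two known families of asymptotically flat black holes with a connected horizon and two rotational symmetries: the Myers-Perry black holes \cite{MP} and the black rings \cite{ER,PS}. They can carry the same mass and angular momenta, so a uniqueness theorem needs further input. This input has been the rod structure \cite{Harmark}, which lists the horizons and the fixed sets of the rotations. A vacuum black hole is determined by its rod structure and its angular momenta \cite{MI,HY1,HY2}. Armas and Harmark \cite{AH} proved a theorem of this type for disconnected spherical and ring horizons in minimal supergravity, using charges and fluxes measured locally. It was extended to general rod structures in \cite{Armas14,AKK}.

All these theorems take the rod structure as given. Even for one horizon there are infinitely many candidates, describing lens space horizons and any number of two-cycles (bubbles) outside the horizon. Khuri, Weinstein and Yamada \cite{KWY} showed that, under a technical condition, every candidate is realized by a vacuum solution away from the axes. The classification problem is thus to decide which of these solutions are regular on the axes.

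For static space-times only the Schwarzschild-Tangherlini solution survives \cite{GIS}. With rotation much less is known. The explicit vacuum black lenses are all singular \cite{Evslin,CT,TM}. Lucietti and Tomlinson \cite{LT1} reduced the problem for each rod structure to algebraic equations, and solved them for the rod structures of the sphere and of the ring. For the simplest lens rod structure they proved non-existence in two singly spinning cases and gave numerical evidence in the doubly spinning case \cite{LT2}. Armas \cite{Armas26} reports an unrefereed algebraic obstruction for that rod structure with two spins, and conjectures that vacuum black lenses do not exist even with additional axis rods. Their existence is also listed as open in \cite{ST}. The corresponding four-dimensional balance problem was recently solved by harmonic map methods \cite{HKWX}.

In this paper we remove the rod structure from the hypotheses of the uniqueness theorem in the vacuum sector. Theorem 1 says that for a connected non-extremal horizon the two known families are the only regular solutions. This proves the conjecture of \cite{Armas26} for such horizons, and also excludes spheres and rings with extra axis rods. Theorem 2 covers any number of horizons, of any topology. It characterizes the space-time by the number of horizons and finitely many asymptotic coefficients, with no local charges. In contrast with \cite{AH}, we set the gauge field to zero. For Theorem 1 this cannot be avoided, since minimal supergravity has regular black lenses \cite{KL,Armas26} and capped black holes \cite{SuT}.

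Our starting point is the result of \cite{LT1} that the metric and the twist potentials on each rod form a rational matrix function (see also \cite{ST}). We do not attempt to solve the resulting algebraic equations. We observe instead that the signs of the residues record which rods are horizons. For one horizon the residues define two orthonormal bases of an auxiliary Minkowski space, in which the mass singles out a time-like vector. The integers describing the rod structure turn out to be minors of a matrix of inner products of these bases. A matrix inequality then shows that the minors are too small for any rod structure other than the two known ones. The linear algebra uses ideas from the theory of rational matrix functions \cite{BGR} and of functions with finitely many negative squares \cite{KrL}.

Section \ref{sec:rod} states our assumptions and defines the axis matrix. Section \ref{sec:axis} determines its poles and constructs the two bases. Section \ref{sec:uniq} proves the two theorems, and Section \ref{sec:disc} discusses their scope. Appendix \ref{app} derives the form of the result of \cite{LT1} that we need.

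\section{From Rod Structure to Axis Data}\label{sec:rod}

We consider an asymptotically flat vacuum black hole space-time with commuting Killing vector fields $\partial_t,\partial_\phi,\partial_\psi$, where $\phi$ and $\psi$ have period $2\pi$. All horizons are non-degenerate. Under the usual global assumptions \cite{HY1,HY2,LT1}, the metric of the domain of outer communication is
\begin{equation}
ds^2=G_{ij}dx^idx^j+e^{2\nu}(dr^2+dz^2),\qquad \det G=-r^2,
\end{equation}
on the half-plane $r>0$. The Einstein equations are
\begin{equation}\label{eom}
\partial_rU+\partial_zV=0,\qquad U=r\,\partial_rG\,G^{-1},\qquad V=r\,\partial_zG\,G^{-1},
\end{equation}
together with equations that give $d\nu$ in terms of $G$.

The line $r=0$ is divided by \emph{nodes} $z_1<\dots<z_n$ into rods $I_a=(z_a,z_{a+1})$, $a=0,\dots,n$, with $z_0=-\infty$ and $z_{n+1}=\infty$. On $I_a$ the kernel of $G$ is spanned by a constant vector $v_a$. Let $\epsilon_a$ be the sign of $G(v_a,v_a)$ near $I_a$. A horizon has $\epsilon_a=-1$. An axis rod has $\epsilon_a=+1$ and
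\begin{equation}
v_a=\alpha_a\partial_\phi+\beta_a\partial_\psi
\end{equation}
with coprime integers $\alpha_a,\beta_a$. We take $v_0=\partial_\phi$ and $v_n=\partial_\psi$, and write $\det(v_a,v_b)=\alpha_a\beta_b-\beta_a\alpha_b$. A node $z_a$ between two axis rods is a \emph{corner}, and there $\det(v_{a-1},v_a)=\pm1$. A horizon $I_h$ lies between two axis rods. With $p=|\det(v_{h-1},v_{h+1})|$, its topology is $S^1\times S^2$ for $p=0$, $S^3$ for $p=1$ and a lens space $L(p,q)$ otherwise.

We use regularity and asymptotic flatness in the following standard form \cite{Harmark,LT1}.\footnote{Conditions (i) and (ii) are smoothness of the metric at the axes and bifurcation surfaces, written in polar or Rindler coordinates. In (ii), $x+iy$ is an isothermal coordinate on the orbit space, so $x$ and $y$ are the two radii up to smooth positive factors. The equality $\Lambda_{22}=\Lambda_{33}$ holds because neither axis has a conical singularity.}
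\begin{itemize}
\item[(i)] Near an interior point of $I_a$, in a basis of Killing fields ending with $v_a$, we have $G=\Lambda\diag(1,1,r^2)$, where $\Lambda$ is an invertible matrix, smooth in $(r^2,z)$.
\item[(ii)] Near a node $z_a$ define $x,y\geq0$ by $(x+iy)^2=2(z-z_a+ir)$. In a basis ending with $v_{a-1},v_a$ we have $G=\Lambda\diag(1,x^2,y^2)$, where $\Lambda$ is invertible and smooth in $(x^2,y^2)$. If the node is a corner, then $\Lambda_{22}=\Lambda_{33}$ at $x=y=0$.
\item[(iii)] For large $R=\sqrt{r^2+z^2}$ put $(x+iy)^2=2(z+ir)$. In the basis $(\partial_t,\partial_\phi,\partial_\psi)$ we have $G=\Lambda\diag(1,x^2,y^2)$ with $\Lambda=\diag(-1,1,1)+O(R^{-1})$. Moreover $\partial_r\Lambda$, $\partial_z\Lambda$, $\Lambda_{12}$ and $\Lambda_{13}$ are $O(R^{-2})$, and $\Lambda_{11}=-1+m/R+o(R^{-1})$.
\end{itemize}
Here $m=4M/3\pi$, and the mass $M$ is positive.\footnote{The slices of constant $t$ are maximal, so the lapse $W$ obeys $\Delta W=WK_{ij}K^{ij}\geq0$. Its flux at infinity, which is a positive multiple of $M$, is therefore at least the sum over horizons of surface gravity times area.}

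We record some consequences. In (ii) and (iii) we have $r=xy$ and
\[
r\,dG\,G^{-1}=r\,d\Lambda\,\Lambda^{-1}+2\Lambda\diag(0,y\,dx,x\,dy)\Lambda^{-1}.
\]
Since $|\nabla x|=|\nabla y|=(x^2+y^2)^{-1/2}$, this and (i) show that $U$ and $V$ are bounded on the half-plane. In (i), the symmetry of $G$ gives $\Lambda_{31},\Lambda_{32}=O(r^2)$, and hence
\begin{equation}\label{UV}
U=2\theta\,(0,0,1)+O(r^2),\qquad V=O(r),\qquad V_{31},V_{32}=O(r^3).
\end{equation}
The covector $\theta(z)$ is the last column of $\Lambda$ on the rod, divided by its last entry. In (ii), the symmetry of $G$ gives $\Lambda_{21},\Lambda_{23}=O(x^2)$ and $\Lambda_{31},\Lambda_{32}=O(y^2)$. Thus at the node
\begin{equation}\label{node}
\det\Lambda=\Lambda_{11}\Lambda_{22}\Lambda_{33},\qquad \operatorname{sign}\Lambda_{22}=\epsilon_{a-1},\qquad \operatorname{sign}\Lambda_{33}=\epsilon_a .
\end{equation}
It also follows that the covector $\theta$ of $I_a$ is smooth up to $z_a$, and that $\theta(v_{a-1})=0$ there.

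A \emph{frame} on $I_a$ is a basis $(k_1,k_2,k_3)$ of Killing fields with $k_3\propto v_a$ and determinant $\pm1$ relative to $(\partial_t,\partial_\phi,\partial_\psi)$. In a frame we normalize $\theta(k_3)=1$, and define on the rod
\begin{equation}
\lambda_{AB}=G(k_A,k_B),\qquad \chi_A'=2\theta(k_A),\qquad A,B=1,2 .
\end{equation}
The $\chi_A$ are the twist potentials of $k_1,k_2$, and each contains an additive constant. The \emph{axis matrix} of the rod is the boundary value of Maison's sigma-model matrix \cite{Maison},
\begin{equation}\label{Fa}
F_a(z)=\begin{pmatrix}\lambda&0\\0&0\end{pmatrix}+\frac1{\det\lambda}\begin{pmatrix}\chi\\1\end{pmatrix}\begin{pmatrix}\chi\\1\end{pmatrix}^{T}.
\end{equation}
It is symmetric, has determinant one, and its inverse is
\begin{equation}\label{Fainv}
F_a^{-1}=Y^T\begin{pmatrix}\lambda^{-1}&0\\0&\det\lambda\end{pmatrix}Y,\qquad Y=\begin{pmatrix}1_2&-\chi\\0&1\end{pmatrix}.
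\end{equation}

Finally, the \emph{mirror} of a solution is obtained by $z\to-z$ and $\phi\leftrightarrow\psi$. It satisfies the same assumptions.

\section{The Axis Matrix}\label{sec:axis}

In this section the number $N$ of horizons is arbitrary. We first find the poles of the axis matrix, and then use its residues to build an inner product space.

\subsection{Poles and their Signs}

For $z\in\overline{I_a}$ and a parameter $w$, let $X_a(z,w)$ be the linear map that sends $c=(c_1,c_2,c_3)$ to the covector $\sigma$ with
\begin{equation}\label{X}
\sigma(k_A)=c_A-\chi_A(z)c_3,\qquad \sigma(k_3)=2(w-z)c_3 .
\end{equation}
The transition matrix at a node is $P_a(w)=X_a(z_a,w)^{-1}X_{a-1}(z_a,w)$. It is real and rational, has determinant $\pm1$, and is holomorphic for $w\neq z_a$.

We write $F$ for $F_n$ in the frame $(\partial_t,\partial_\phi+\partial_\psi,\partial_\psi)$. This choice, which comes from \cite{GS}, keeps $F$ finite at infinity.

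\medskip\noindent\textbf{Lemma 1:} \emph{For any choice of frames and constants, each $F_a$ extends to a rational function of $w$ with no finite poles away from the nodes, and}
\begin{equation}\label{glue}
F_a=P_aF_{a-1}P_a^T .
\end{equation}
\emph{There is a unique choice of the constants on $I_n$ for which}
\begin{equation}
F(\infty)=\Sigma\equiv-\begin{pmatrix}1&0&0\\0&0&1\\0&1&0\end{pmatrix}.
\end{equation}
\emph{With this choice}
\begin{equation}\label{asym}
F_{11}=-1+\frac mw+O(w^{-2}),\qquad F_{13}=O(w^{-2}),\qquad F_{33}=-\frac1{2w}+O(w^{-2}),
\end{equation}
\emph{and the matrix of the mirror solution is $\tilde F(w)=\Sigma F(-w)^{-1}\Sigma$.}
\medskip

This is in substance due to Lucietti and Tomlinson \cite{LT1}. Since our argument depends on every sign, we prove it in Appendix \ref{app}. The next lemma gives the signs of the residues.

\medskip\noindent\textbf{Lemma 2:} \emph{There are non-zero vectors $u_a,p_a\in\R^3$ such that}
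\begin{equation}\label{poles}
F(w)=\Sigma+\sum_{a=1}^n\epsilon_a\frac{u_au_a^T}{z_a-w},\qquad
F(w)^{-1}=\Sigma-\sum_{a=1}^n\epsilon_{a-1}\frac{p_ap_a^T}{z_a-w}.
\end{equation}

\noindent\emph{Proof.} We have $F=QF_aQ^T$, where $Q=P_n\cdots P_{a+1}$ is real, holomorphic and invertible at $z_a$. It is therefore enough to find the singular parts of $F_a$ and $F_a^{-1}$ at $z_a$. As these are rational, we may approach $z_a$ along $I_a$, where $y=0$ and $x^2=2(z-z_a)$.

On $I_a$, $\lambda$ is the metric on Killing fields modulo $v_a$. In the basis of (ii) it has entries $\Lambda_{11}$, $\Lambda_{12}x^2$ and $\Lambda_{22}x^2$. Since $\det\Lambda<0$, equation \eqref{node} shows that $\det\lambda$ has a simple zero at $z_a$, with derivative of sign $-\epsilon_a$. With \eqref{Fa} this gives the first formula. The singular part of $\lambda^{-1}$ is $v_{a-1}v_{a-1}^T/[2\Lambda_{22}(z-z_a)]$, with $v_{a-1}$ taken modulo $v_a$. With \eqref{Fainv} and \eqref{node} this gives the second. \hfill$\square$

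\subsection{Two Orthonormal Bases}

Fix a node, put $\delta=z_a-w$ and expand
\[
F=\epsilon_a\frac{u_au_a^T}\delta+F^{[0]}+\delta F^{[1]}+\dots,\qquad
F^{-1}=-\epsilon_{a-1}\frac{p_ap_a^T}\delta+H^{[0]}+\dots
\]
At order $\delta^{-2}$, the identity $FF^{-1}=1$ gives $u_a\cdot p_a=0$. At order $\delta^{-1}$ it gives $\epsilon_au_au_a^TH^{[0]}=\epsilon_{a-1}F^{[0]}p_ap_a^T$. Hence there is a number $O_{aa}$ with
\begin{equation}\label{Odiag}
\lim_{w\to z_a}Fp_a=-\epsilon_aO_{aa}u_a,\qquad \lim_{w\to z_a}F^{-1}u_a=-\epsilon_{a-1}O_{aa}p_a .
\end{equation}
We define the off-diagonal entries of an $n\times n$ matrix $O$ by
\begin{equation}\label{Ooff}
(z_a-z_b)O_{ab}=u_a\cdot p_b ,
\end{equation}
an equation which also holds for $a=b$.

Let $\mathcal K$ be $\R^n$ with basis $\ee_a$ and inner product $\ip{\ee_a}{\ee_b}=\epsilon_a\delta_{ab}$. It has exactly $N$ negative directions. Writing $u_a^{(i)},p_a^{(i)}$ for components, we define
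\begin{equation}
\ff_b=\sum_aO_{ab}\ee_a,\qquad \uu_i=\sum_au_a^{(i)}\ee_a,\qquad \nn=\sqrt2\,\uu_3 .
\end{equation}
By \eqref{poles} we have $F_{ij}=\Sigma_{ij}-\ip{\uu_i}{\uu_j}/w+O(w^{-2})$. So \eqref{asym} says that
\begin{equation}\label{norms}
\ip{\uu_1}{\uu_1}=-m<0,\qquad \ip{\uu_1}{\nn}=0,\qquad \ip\nn\nn=1 .
\end{equation}
Let $E$ be the orthogonal complement of $\uu_1$ and $\nn$. It has dimension $n-2$.

\medskip\noindent\textbf{Lemma 3:} \emph{The $\ff_a$ form a basis of $\mathcal K$ with $\ip{\ff_a}{\ff_b}=\epsilon_{a-1}\delta_{ab}$, and}
\begin{equation}\label{uf}
\ip{\uu_1}{\ff_b}=p_b^{(1)},\qquad \ip{\uu_2}{\ff_b}=p_b^{(3)},\qquad \ip{\uu_3}{\ff_b}=p_b^{(2)} .
\end{equation}
\emph{For every $\xi\in E$ and every $z_*\in\R$,}
\begin{equation}\label{key}
\sum_a\epsilon_a(z_a-z_*)\ip{\ee_a}\xi^2=\sum_a\epsilon_{a-1}(z_a-z_*)\ip{\ff_a}\xi^2 .
\end{equation}

\noindent\emph{Proof.} Inserting \eqref{poles} in the first equation of \eqref{Odiag} gives
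\begin{equation}\label{sumrule}
\sum_a\epsilon_aO_{ab}u_a=-\Sigma p_b ,
\end{equation}
which is \eqref{uf}. By \eqref{Ooff} and \eqref{sumrule},
\[
(z_b-z_c)\ip{\ff_b}{\ff_c}=\sum_a\epsilon_a\,(O_{ab}\,u_a\cdot p_c-O_{ac}\,u_a\cdot p_b)=-p_c^T\Sigma p_b+p_b^T\Sigma p_c=0 .
\]
For the norms, multiply $FF^{-1}=1$ on the left by $p_a^T$ and take the term of order $\delta^0$. Using \eqref{Odiag} we get $\epsilon_aO_{aa}^2-p_a^TF^{[1]}p_a=\epsilon_{a-1}$. By \eqref{poles}, $-p_a^TF^{[1]}p_a=\sum_{c\neq a}\epsilon_cO_{ca}^2$. Thus $\ip{\ff_a}{\ff_a}=\epsilon_{a-1}$.

Now define operators by $Z\ee_a=z_a\ee_a$ and $Z'\ff_a=z_a\ff_a$. Equation \eqref{Ooff} reads $(Z-Z')\ff_b=\sum_ip_b^{(i)}\uu_i$. With \eqref{uf} this becomes
\[
(Z-Z')\xi=\ip{\uu_1}\xi\uu_1+\ip{\uu_3}\xi\uu_2+\ip{\uu_2}\xi\uu_3
\]
for all $\xi\in\mathcal K$. For $\xi\in E$ it follows that $\ip\xi{(Z-z_*)\xi}=\ip\xi{(Z'-z_*)\xi}$. Expanding each side in its own eigenbasis gives \eqref{key}. \hfill$\square$

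\section{Uniqueness of Black Holes without Rod Structure}\label{sec:uniq}

The main result of the paper is the following.

\medskip\noindent\textbf{Theorem 1:} \emph{Let a five-dimensional, stationary, asymptotically flat vacuum black hole have two commuting rotational Killing vector fields and be regular as in Section \ref{sec:rod}. If its horizon is connected and non-degenerate, then its domain of outer communication is isometric to that of a Myers-Perry black hole or of a Pomeransky-Sen'kov black ring.}
\medskip

The second family includes the singly spinning rings of \cite{ER}. We first express the rod directions through the two bases, and then bound them using \eqref{key}.

\subsection{Rod Directions as Minors}

For a real number $s$ put $O_{cd}(s)=O_{cd}+2s\,u_c^{(3)}p_d^{(2)}$. For a set $S$ of nodes, $\det_S$ denotes the principal minor with rows and columns in $S$. It equals one if $S$ is empty.

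\medskip\noindent\textbf{Lemma 4:} \emph{(a) Suppose that $I_b,\dots,I_n$ are axis rods, and let $S=\{b+1,\dots,n\}$. Then $p_c^{(1)}=0$ for $c\in S$, $p_n^{(2)}\neq0$ if $S$ is not empty, and}
\[
\det\nolimits_SO(s)=\pm\big(\beta_b-(1+s)\alpha_b\big).
\]
\emph{(b) Suppose that $I_0,\dots,I_a$ are axis rods, and let $S=\{1,\dots,a\}$. Then $u_c^{(1)}=0$ for $c\in S$, $u_1^{(3)}\neq0$ if $S$ is not empty, and}
\[
\det\nolimits_SO(s)=\pm\big(\alpha_a-(1+s)\beta_a\big).
\]
\emph{In both cases the sign does not depend on $s$.}
\medskip

\noindent\emph{Proof.} We show that crossing a corner performs one step of Gaussian elimination on $O(s)$.

\emph{Transformation rule.} The definition \eqref{Odiag}, \eqref{Ooff} of $O_{cd}$ involves $F$ only near $z_c$ and $z_d$. Suppose that $Q(w)$ is real, holomorphic and invertible at these two points. Under $F\to QFQ^T$ we have $u_c\to Q(z_c)u_c$ and $p_d\to Q(z_d)^{-T}p_d$, and
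\begin{equation}\label{rule}
O_{cd}\to O_{cd}+p_d^T\,Q(z_d)^{-1}\,\frac{Q(z_c)-Q(z_d)}{z_c-z_d}\,u_c .
\end{equation}
For $c\neq d$ this is immediate. For $c=d$ the quotient means $Q'(z_c)$, and the rule follows from \eqref{Odiag} by expanding $Q(w)^TQ(z_c)^{-T}p_c$ to first order in $w-z_c$.

\emph{Choice of frames.} Put $\eta=\partial_\phi+(1+s)\partial_\psi$ and $\tau_a=\det(\eta,v_a)=\beta_a-(1+s)\alpha_a$ for $b\leq a\leq n$. Exclude the finitely many $s$ for which some $\tau_a$ vanishes. On $I_b,\dots,I_n$ use the frames $(\partial_t,\eta,v_a/\tau_a)$. On $I_n$ this leaves $\lambda$ and $\chi_1$ unchanged and adds $2sz$ to $\chi_2$. We fix the constants on the other rods by making $\chi_A$ continuous at the corners. Then $F_n=QFQ^T$ with $Q=1+2sw\,E_{23}$, where $E_{23}$ is the matrix unit. By \eqref{rule}, the matrix associated with $F_n$ is $O(s)$. The components $p^{(1)}_c$ and $p^{(2)}_c$ are unchanged.

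\emph{One corner.} Let $b<a\leq n$, and evaluate all quantities of $I_a$ at $z_a$. The two frames are related by
\begin{equation}\label{q}
\frac{v_{a-1}}{\tau_{a-1}}=\frac{v_a}{\tau_a}+q\eta,\qquad q=\frac{\Delta}{\tau_{a-1}\tau_a},\qquad \Delta=\det(v_{a-1},v_a).
\end{equation}
From \eqref{X} we find
\[
P_a^{-1}=1+\frac{q}{2(w-z_a)}\,\bar u\,\bar p^{\,T},\qquad \bar u=(\chi_1,\chi_2,1)^T,\quad \bar p=(0,1,-\chi_2)^T .
\]
By \eqref{q}, $\eta=v_{a-1}/(q\tau_{a-1})$ modulo $v_a$, so $\lambda_{12}$ and $\lambda_{22}$ vanish at $z_a$. Equations \eqref{Fa}, \eqref{Fainv} and \eqref{Odiag} then give the residue vectors of $F_a$ at $z_a$, up to sign, and the corresponding diagonal entry:
\[
\hat u=\frac{\bar u}{\sqrt{-\lambda_{11}\lambda_{22}'}},\qquad
\hat p=\frac{\bar p}{\sqrt{\lambda_{22}'}},\qquad
\hat O=\frac{\chi_2'}{\sqrt{-\lambda_{11}}\,\lambda_{22}'} .
\]
Since $\theta(v_{a-1})=0$ at the corner, \eqref{q} gives $\chi_2'=-2/q$. Hence
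\begin{equation}\label{Pinv}
P_a^{-1}=1-\frac{\hat u\,\hat p^{\,T}}{\hat O\,(w-z_a)} .
\end{equation}
Now use (ii) in the basis $(\partial_t,v_{a-1},v_a)$. We have $\lambda_{11}=\Lambda_{11}$ and $\lambda_{22}'=2\Lambda_{22}/(q\tau_{a-1})^2$. Also $\Lambda_{11}\Lambda_{22}\Lambda_{33}=-\Delta^2$, because $\det G=-\Delta^2r^2$ in this basis. The regularity condition $\Lambda_{22}=\Lambda_{33}$ gives $\sqrt{-\Lambda_{11}}\,\Lambda_{22}=|\Delta|$, and so
\begin{equation}\label{pivot}
|\hat O|=\frac{|q|\,\tau_{a-1}^2}{|\Delta|}=\left|\frac{\tau_{a-1}}{\tau_a}\right| .
\end{equation}

\emph{Elimination.} By \eqref{glue} we pass from $F_a$ to $F_{a-1}$ with $Q=P_a^{-1}$. Insert \eqref{Pinv} in \eqref{rule} and use $\hat u\cdot\hat p=0$. For $c,d<a$ the entries associated with $F_a$ change by
\[
O_{cd}\to O_{cd}-O_{ca}O_{ad}/O_{aa},\qquad O_{aa}=\hat O .
\]
This is Gaussian elimination with pivot $\hat O$. Eliminating $a=n,\dots,b+1$ in turn and multiplying the pivots \eqref{pivot}, we obtain $|\det_SO(s)|=|\tau_b/\tau_n|=|\tau_b|$. Both $\det_SO(s)$ and $\tau_b$ are polynomials in $s$. They therefore agree for all $s$, up to one overall sign.

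For $c\in S$, the residue vector of $F_n^{-1}$ at $z_c$ is obtained from the vector $\hat p$ of that corner by applying $P_a(z_c)^{-T}$ for $a>c$. Each factor adds a multiple of some $\hat p$, and all of these have vanishing first component. Thus $p_c^{(1)}=0$. For $c=n$ there are no factors, so $p_n^{(2)}\neq0$. This proves (a).

For (b), keep the labels of the nodes and pass to the mirror. By Lemma 1 its residue vectors are $\tilde u_c=\Sigma p_c$ and $\tilde p_c=\Sigma u_c$. Equations \eqref{Odiag} and \eqref{Ooff} give $\tilde O(s)=O(s)^T$. So (b) is (a) for the mirror. \hfill$\square$
\medskip

From now until Section \ref{sec:multi} there is a single horizon $I_h$. Then $\mathcal K$ is a Minkowski space and $\uu_1$ is time-like, so \emph{$E$ is positive definite}. The corners form the two sets
\[
\mathcal L=\{1,\dots,h-1\},\qquad \mathcal R=\{h+2,\dots,n\},
\]
either of which may be empty. Their total number $\ell=n-2$ equals the dimension of $E$. Define
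\begin{equation}
(\mathbf A_c,\mathbf B_c)=(\ee_c,\ff_c)\quad\text{for }c\in\mathcal L,\qquad
(\mathbf A_c,\mathbf B_c)=(\ff_c,\ee_c)\quad\text{for }c\in\mathcal R .
\end{equation}
Let $A_c$ and $B_c$ be the orthogonal projections of these vectors onto $E$. In an orthonormal basis of $E$ they are the columns of two $\ell\times\ell$ matrices $A$ and $B$.

\medskip\noindent\textbf{Lemma 5:} \emph{Each $\mathbf A_c$ is orthogonal to $\uu_1$, and $|A_c|\leq1$. The inequality is strict if the corner is $c=1$ or $c=n$. For $0\leq a<h<b\leq n$ and $S=\{1,\dots,a\}\cup\{b+1,\dots,n\}$,}
\begin{equation}\label{minor}
\det\nolimits_S(A^TB)=\pm\det(v_a,v_b).
\end{equation}

\noindent\emph{Proof.} At a corner $\epsilon_c=\epsilon_{c-1}=1$, so $\ee_c$ and $\ff_c$ are unit space-like vectors and $\ip{\uu_i}{\ee_c}=u_c^{(i)}$. Lemma 4 and \eqref{uf} give $\ip{\uu_1}{\mathbf A_c}=0$. Hence $|A_c|^2=1-\ip\nn{\mathbf A_c}^2$, and Lemma 4 also gives $\ip\nn{\mathbf A_c}\neq0$ for $c=1,n$. Furthermore $A^TB=T(-1)$, where
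\[
T_{cd}(s)=\ip{\mathbf A_c}{\mathbf B_d}+s\ip{\mathbf A_c}\nn\ip\nn{\mathbf B_d}.
\]
The $\mathcal L$ block of $T(s)$ is that of $O(s)$, and the $\mathcal R$ block is that of $O(s)^T$. Let $d_L(s)$ and $d_R(s)$ be their minors on the two parts of $S$. These are the affine functions of Lemma 4.

The matrix $T(0)$ is block diagonal, because both bases are orthogonal. So is the adjugate of its restriction to $S$. The formula $\det(X+s\,\xi\zeta^T)=\det X+s\,\zeta^T\operatorname{adj}(X)\xi$ then gives
\[
\det\nolimits_ST(s)=d_L(0)d_R(0)+s\,[d_L'd_R(0)+d_L(0)d_R']=d_L(s)d_R(s)-s^2d_L'd_R' .
\]
At $s=-1$ this is $\pm(\alpha_a\beta_b-\beta_a\alpha_b)$. \hfill$\square$

\subsection{Proof of the Uniqueness Theorem}\label{sec:proof}

Choose $z_*$ inside the horizon rod and put $D_a=|z_a-z_*|>0$. The only negative sign among the $\epsilon_a$ is $\epsilon_h$. The nodes $h$ and $h+1$ therefore have positive coefficients on the left of \eqref{key} and negative coefficients on the right. Moving terms across, we obtain for all $\xi\in E$
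\begin{equation}\label{balance}
\sum_{c\in\mathcal L\cup\mathcal R}D_c\ip{B_c}\xi^2+\sum_{a=h,h+1}D_a\big(\ip{\ee_a}\xi^2+\ip{\ff_a}\xi^2\big)=\sum_{c\in\mathcal L\cup\mathcal R}D_c\ip{A_c}\xi^2 .
\end{equation}
With $D=\diag(D_c)$ this implies the matrix inequality
\begin{equation}\label{ineq}
0\leq BDB^T\leq ADA^T .
\end{equation}

\medskip\noindent\textbf{I. If there is a corner, the horizon is a ring.}
Let $\ell\geq1$. Then at least one of the nodes $1$ and $n$ is a corner. Taking determinants in \eqref{ineq} gives $|\det B|\leq|\det A|$. By Lemma 5 and Hadamard's inequality,
\begin{equation}\label{nolens}
|\det(v_{h-1},v_{h+1})|=|\det A\,\det B|\leq(\det A)^2\leq\prod_c|A_c|^2<1 .
\end{equation}
The left side is an integer, so it vanishes. Thus $v_{h+1}=\pm v_{h-1}$. Since $|\det B|\leq|\det A|$, it also follows that $\det B=0$.

\medskip\noindent\textbf{II. There is at most one corner.}
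Suppose that $\ell\geq2$. As $\det B=0$, there is a unit vector $\omega\in E$ orthogonal to all $B_c$. Let $x_c$ be the determinant of $A$ with column $c$ replaced by $\omega$, and define $y_c$ in the same way from $B$. Add $t\,\omega\omega^T$ to the two matrices in \eqref{ineq}, take determinants and let $t\to\infty$. The Cauchy-Binet formula gives
\begin{equation}\label{adj}
\sum_c\frac{y_c^2}{D_c}\leq\sum_c\frac{x_c^2}{D_c}.
\end{equation}
Let $J$ be the set of innermost corners: it contains $h-1$ if $\mathcal L$ is not empty, and $h+2$ if $\mathcal R$ is not empty. We compare both sides of \eqref{adj} with $\sum_{c\in J}1/D_c$.

For the right side, we claim that $\sum_{c\in\mathcal R}x_c^2\leq1$. The $\mathbf A_c$ with $c\in\mathcal R$ are orthonormal vectors in the Euclidean space $\uu_1^\perp$. If we rotate them among themselves, their projections onto $E$ still have length at most one. Since $x=\operatorname{adj}(A)\,\omega$, the vector $(x_c)_{c\in\mathcal R}$ is rotated too, and we can arrange that it has at most one non-zero entry. That entry is a determinant whose columns have length at most one, which proves the claim. The same argument applies to $\mathcal L$. On each side of the horizon $D_c$ is smallest at the innermost corner. Hence
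\begin{equation}\label{upper}
\sum_c\frac{x_c^2}{D_c}\leq\sum_{c\in J}\frac1{D_c}.
\end{equation}

For the left side, multiply the two determinants $x_c$ and $y_c$. Because $\omega$ is a unit vector orthogonal to every $B_d$, the product is the principal minor of $A^TB$ with $c$ omitted. By \eqref{minor} and part I,
\begin{align*}
|x_{h+2}\,y_{h+2}|&=|\det(v_{h-1},v_{h+2})|=|\det(v_{h+1},v_{h+2})|=1,\\
|x_{h-1}\,y_{h-1}|&=|\det(v_{h-2},v_{h+1})|=|\det(v_{h-2},v_{h-1})|=1,
\end{align*}
whenever the corner in question exists. Since $\ell\geq2$, for each $c\in J$ one of the nodes $1,n$ is a corner different from $c$. The determinant $x_c$ thus contains a column of length less than one. So $|x_c|<1$ and $|y_c|>1$, which gives
\begin{equation}\label{lower}
\sum_c\frac{y_c^2}{D_c}>\sum_{c\in J}\frac1{D_c}.
\end{equation}
The inequalities \eqref{adj}, \eqref{upper} and \eqref{lower} contradict each other. Therefore $\ell\leq1$.

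\medskip\noindent\textbf{III. The remaining rod structures.}
Writing $H$ for the horizon, parts I and II leave only
\[
(\partial_\phi,H,\partial_\psi),\qquad(\partial_\phi,H,\partial_\phi,\partial_\psi),\qquad(\partial_\phi,\partial_\psi,H,\partial_\psi).
\]
The third is the mirror of the second. We now use two published results. A regular non-extremal vacuum solution with the first rod structure is a Myers-Perry black hole \cite{MI,LT1}. A regular non-extremal vacuum solution with the second is a Pomeransky-Sen'kov black ring \cite[Section 5]{LT1}. This proves Theorem 1. \hfill$\square$

\subsection{Application to the Black Ring}

As an illustration of \eqref{balance}, take the ring of \cite{ER} rotating along $\psi$, with nodes $(z_1,z_2,z_3)=(-c,c,1)$ and $0<c<1$. Here $h=1$, and $z_3$ is the only corner. The field $\partial_\phi$ is orthogonal to $\partial_t$ and $\partial_\psi$, and on $I_3$ \cite{Harmark}
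\[
G_{\phi\phi}=\frac{2(z+c)(z-1)}{z-c}.
\]
In the frame $(\partial_t,\partial_\phi,\partial_\psi)$ this function is a diagonal block of the axis matrix. Its pole and its zeros give
\[
u_2=\big(0,2\sqrt{c(1-c)},0\big)^T,\qquad \big(p_1^{(2)}\big)^2=\frac c{1+c},\qquad \big(p_3^{(2)}\big)^2=\frac{1-c}{2(1+c)} .
\]
So $E$ is spanned by $\ee_2$, and
\[
O_{21}^2=\frac{1-c}{1+c},\qquad O_{22}=0,\qquad O_{23}^2=\frac{2c}{1+c}.
\]
Thus $B_3=0$ and $|A_3|^2=2c/(1+c)<1$, as part I requires. For $z_*=0$ and $\xi=\ee_2$, both sides of \eqref{balance} equal $2c/(1+c)$.

\subsection{Generalization to Disconnected Horizons}\label{sec:multi}

We return to an arbitrary number of horizons. Expand the axis matrix at infinity,
\begin{equation}
F(z)=\Sigma-\sum_{k\geq0}\frac{\mathcal M_k}{z^{k+1}},\qquad \mathcal M_k=\sum_a\epsilon_az_a^k\,u_au_a^T .
\end{equation}
Once the origin of $z$ is chosen, the \emph{moments} $\mathcal M_k$ are determined by the metric in any neighborhood of infinity. They are analogous to the axis coefficients of the Ernst potential in four dimensions \cite{FHP}. Whether multipole moments can replace the rod structure in five dimensions was asked in \cite{TOS}. For the moments defined here, finitely many are enough.

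\medskip\noindent\textbf{Theorem 2:} \emph{Consider two vacuum space-times as in Section \ref{sec:rod}. Suppose that the first has $N$ horizons and $n$ nodes, and that the second has at most $N$ horizons, of any topology, and any rod structure. If their moments $\mathcal M_0,\dots,\mathcal M_{2n}$ agree, then their domains of outer communication are isometric.}
\medskip

\noindent\emph{Proof.} We mark quantities of the second space-time with a bar. To an $\R^3$-valued polynomial $\pi(w)$ of degree at most $n$ assign the vector
\[
\iota\pi=\sum_a\big(u_a\cdot\pi(z_a)\big)\ee_a\in\mathcal K,
\]
and likewise $\bar\iota\pi\in\bar{\mathcal K}$. Inner products of such vectors involve only $\mathcal M_0,\dots,\mathcal M_{2n}$, so they are the same in $\mathcal K$ and in $\bar{\mathcal K}$. The map $\iota$ is onto, by Lagrange interpolation and $u_a\neq0$. Hence the image of $\bar\iota$ contains a negative definite subspace of dimension $N$. Since $\bar{\mathcal K}$ has at most $N$ negative directions, the orthogonal complement of this subspace is positive definite.

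Let $\Pi(w)=\prod_a(w-z_a)$, and take $\pi=\Pi\,e$ with $e\in\R^3$. Then $\iota\pi=0$. So $\bar\iota\pi$ has zero norm and lies in that complement, and must vanish. As $e$ is arbitrary and $\bar u_a\neq0$, every node of the second space-time is a zero of $\Pi$. Then $\Pi\,(F-\bar F)$ is a polynomial which vanishes at infinity, and so $F=\bar F$.

The rest is the standard argument that axis data determine the solution. Near $I_n$, extend \eqref{Fa} off the axis using $\lambda_{AB}=G(k_A,k_B)$ and the twist potentials $d\chi_A=U_{A3}\,dz-V_{A3}\,dr$. By (i) this gives a smooth axisymmetric matrix function $\mathcal F$ on an open subset of $\R^3$, which satisfies $\nabla^2\mathcal F=\nabla\mathcal F\,\mathcal F^{-1}\cdot\nabla\mathcal F$ \cite{Maison}. By elliptic regularity $\mathcal F$ is analytic. The equation expresses $4j^2$ times the coefficient of $r^{2j}$ through lower coefficients, so $F$ determines $\mathcal F$ near the axis.

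In turn $\mathcal F$ determines $G$ there. Indeed, write $G_{A3}=\lambda_{AB}a^B$. Then $a^B=0$ on the axis and $r\,\partial_z\chi_A=-\det\lambda\;\lambda_{AB}\partial_ra^B$, while $G_{33}$ follows from $\det G=-r^2$. By \eqref{eom}, $G$ is analytic for $r>0$, so $G=\bar G$ everywhere. Finally $d\nu$ is determined by $G$, and the constant in $\nu$ by asymptotic flatness. \hfill$\square$

\section{Discussion}\label{sec:disc}

We have classified the non-extremal, asymptotically flat vacuum black holes in five dimensions with two rotational symmetries and a connected horizon. Of the infinitely many rod structures allowed by the earlier uniqueness theorems, only those of the sphere and the ring occur. Consequently, the charged solutions of \cite{SuT,Armas26} cannot be deformed into regular non-extremal vacuum solutions with the same rod directions. For disconnected horizons, the rod structure and the local angular momenta used in \cite{AH} are fixed in vacuum by the number of horizons and finitely many moments.

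The proof also measures how far a black lens is from balance. Suppose that a solution has one horizon and at least one corner, and that its only defects are cone angles $2\pi\gamma_a$ on the finite axis rods. Conditions (i)--(iii) then hold for the vectors $v_a/\gamma_a$, with $\gamma_0=\gamma_n=1$. Integrality was not used in deriving \eqref{nolens}. For a horizon $L(p,q)$ that inequality gives $\gamma_{h-1}\gamma_{h+1}>p$. One of the two axes meeting the horizon therefore has a cone angle larger than $2\pi\sqrt p$, whatever the angular momenta.

Several cases remain outside our results. With $N$ horizons the space $E$ has $N-1$ negative directions, so Section \ref{sec:proof} does not apply. We have not determined which rod structures are regular for $N>1$. It is natural to ask whether they are just the concentric rings, with or without a central sphere, considered in \cite{AH}. Extremal horizons do not satisfy condition (ii) and need a separate local analysis. We also say nothing about solutions with only one rotational symmetry. Finally, it would be interesting to find the analogue of \eqref{balance} in minimal supergravity, where it might show how much flux is needed to support a lens or a bubble.

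\appendix

\section{Integration of the Linear System}\label{app}

Here we prove Lemma 1, following the strategy of \cite{LT1}. Let $\mu_\pm=w-z\pm\sqrt{r^2+(w-z)^2}$. For real $w$ we take the positive root and work on the whole half-plane. For complex $w$ we work in the region $R>|w|$, with the root asymptotic to $R$. Equation \eqref{eom} is the integrability condition of the Belinski-Zakharov system \cite{BZ}
\begin{equation}\label{lax}
d\Psi_\pm=\mathcal A_\pm\Psi_\pm,\qquad
\mathcal A_\pm=U\,\frac{r\,dr-\mu_\pm dz}{\mu_\pm^2+r^2}+V\,\frac{r\,dz+\mu_\pm dr}{\mu_\pm^2+r^2}.
\end{equation}
The columns of $\Psi_\pm$ are covectors, and the one-form multiplying $U$ is $\frac12d\log\mu_\pm$. From $\mu_+\mu_-=-r^2$ we get $\mathcal A_++\mathcal A_-=dG\,G^{-1}$. Since $G^{-1}\mathcal A_\pm$ is symmetric, the matrix
\[
\mathcal S(w)=\Psi_-^TG^{-1}\Psi_+
\]
does not depend on $(r,z)$.

\medskip\noindent\emph{Boundary values.} Let $w$ be real. On $r=0$ we have $\mu_+=2(w-z)$ for $z<w$, and $\mu_-=2(w-z)$ for $z>w$. Near these parts of the boundary the respective $\mathcal A_\pm$ is bounded. So $\Psi_\pm$ extends continuously to them, including the nodes. By \eqref{UV}, each column obeys
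\begin{equation}\label{axisode}
\partial_z\sigma=\frac{\sigma(k_3)}{z-w}\,\theta
\end{equation}
along a rod. The general solution is \eqref{X}. The same holds for complex $w$ on the far parts of $I_0$ and $I_n$. We normalize $\Psi_+=X_0$ on the far part of $I_0$, and $\Psi_-=X_n$ on the far part of $I_n$. For $w\in I_a$, continuity at the nodes gives $\Psi_\pm=X_aC_\pm$ on the two parts of $I_a$, where
\[
C_+=P_a\cdots P_1,\qquad C_-=(P_n\cdots P_{a+1})^{-1}.
\]

\medskip\noindent\emph{$\mathcal S$ is a polynomial.} Take a semicircle of large radius $R$, and let $|w|\leq R/4$. Integrate $\Psi_+$ along its left half and $\Psi_-$ along its right half, up to the point $(r,z)=(R,0)$. On these arcs $|\mu_\pm|$ is comparable to $R$, and $|\mu_\pm^2+r^2|$ to $R^2$. As $U$ and $V$ are bounded, $\mathcal A_\pm=O(1/R)$, and it is holomorphic in $w$. The initial values are $O(R)$, and $G^{-1}$ is bounded at the end point. Hence $\mathcal S$ is entire and $O(|w|^2)$, so it is a polynomial.

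\medskip\noindent\emph{The value of $\mathcal S$ on a rod.} Let $w\in I_a$. Work in the frame of $I_a$ and write $\Psi_\pm=\diag(1,1,\mu_\pm)\hat\Psi_\pm$. In a small quarter disc $\pm(w-z)\geq0$ around $(0,w)$ we have $|\mu_\pm|\geq r$, and both one-forms in \eqref{lax} are $O(1/|\mu_\pm|)$. The rescaling multiplies the entries $(A,3)$ of $\mathcal A_\pm$ by $\mu_\pm$, divides the entries $(3,A)$ by $\mu_\pm$, and subtracts $d\log\mu_\pm$ from the entry $(3,3)$. By \eqref{UV} the result is bounded.

So $\hat\Psi_\pm$ has a limit at $(0,w)$. Computed along the rod, this limit is $Y(w)C_\pm$. On the line $z=w$ we have $\mu_\pm=\pm r$, and by (i)
\[
\diag(1,1,-r)\,G^{-1}\diag(1,1,r)\to\begin{pmatrix}\lambda^{-1}&0\\0&\det\lambda\end{pmatrix}\qquad(r\to0).
\]
Comparing with \eqref{Fainv} gives $\mathcal S=C_-^TF_a^{-1}C_+$. In particular $\det\mathcal S=\pm1$, so $\mathcal S^{-1}$ is a polynomial, and
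\begin{equation}\label{product}
F_a=P_a\cdots P_1\,\mathcal S^{-1}(P_n\cdots P_{a+1})^{-T}.
\end{equation}
This proves rationality, the location of the poles and \eqref{glue}.

\medskip\noindent\emph{Behavior at infinity.} On $I_n$, in the frame $(\partial_t,\partial_\phi+\partial_\psi,\partial_\psi)$, condition (iii) gives
\[
\lambda_{11}=-1+m/z+o(1/z),\qquad \lambda_{12}=O(1/z),\qquad \lambda_{22}=2z+O(1),
\]
as well as $\chi_1'=O(z^{-2})$ and $\chi_2=2z+o(z)$. Choose $\chi_1(\infty)=0$. Then every entry of $F$ except $F_{22}$ tends to that of $\Sigma$, and \eqref{asym} holds since $F$ is rational. The entry $F_{22}$ is $o(z)$ and rational, so it has a finite limit. Adding constants $(\delta_1,\delta_2)$ to $\chi$ changes $F_{12}(\infty)$ by $-\delta_1$ and $F_{22}(\infty)$ by $-2\delta_2$. Exactly one choice therefore gives $F(\infty)=\Sigma$.

\medskip\noindent\emph{The mirror.} On $I_0$ use the frame $(\partial_t,\partial_\phi+\partial_\psi,-\partial_\phi)$. The covector $\sigma_0=d\psi-d\phi$ has components $(0,0,1)$ in the frames of both $I_0$ and $I_n$. We have
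\[
P\equiv P_n\cdots P_1=X_n(z_n,w)^{-1}\,\mathcal T\,X_0(z_1,w),
\]
where $\mathcal T$ is the transport by \eqref{axisode} from $z_1$ to $z_n$. As $w\to+\infty$ we have $\mathcal T=1+O(1/w)$, and hence $\mathcal TX_0c=2wc_3\sigma_0+O(1)$. By \eqref{X}, $Pc$ is then bounded, its third component tends to $c_3$, and $Pc\to c$ if $c_3=0$. So $P(\infty)$ is a constant matrix of the same form as $Y$. We choose the constants in $\chi$ on $I_0$ so that $P(\infty)=1$.

The polynomial $\mathcal S=F^{-1}P$ now tends to $\Sigma^{-1}=\Sigma$, and is therefore equal to $\Sigma$. Equation \eqref{product} gives $F=P\Sigma$ and $F_0=\Sigma P^{-T}=\Sigma F^{-1}\Sigma$. In the mirror solution $I_0$ becomes the last rod, and its standard frame differs from ours by the sign of $k_3$. Both $\theta$ and $dz$ change sign, so $\lambda$ and $\chi$ keep their values at each point. Since $F_0(\infty)=\Sigma$, the constants are also the standard ones. Thus $\tilde F(w)=F_0(-w)=\Sigma F(-w)^{-1}\Sigma$. \hfill$\square$

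\end{document}
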